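\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{N-1}}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\pl}{(-\Delta_p)^s}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title{\large\bf Boundary behaviour for nonlocal $p$-Laplace type operators without homogeneity, with applications to Hopf-type lemmas and to the exponents of cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the boundary behaviour of solutions for every rotation invariant energy $\iint G(z,u(x+z)-u(x))\,\nu(dz)\,dx$ in which $G$ is strictly convex and grows between two powers. Apart from the L\'evy integrability condition, the measure $\nu$ is arbitrary. In $C^{1,1}$ sets we obtain the optimal decay and a matching Hopf lemma, with an explicit profile. For the torsion function the constants depend on the operator only through the two powers.

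The same profile governs rough sets in the mean. The Hopf bound holds in the mean in every bounded open set, and the matching upper bound holds in Lipschitz domains.

As an application, we prove that for $sp>N-1$ the infimum of the exponents of the fractional $p$-Laplacian in cones is exactly $s-\frac{N-1}p$. This is the best decay exponent valid in all Lipschitz domains.
\end{abstract}

\section{Introduction}

The rate at which a solution of a nonlocal Dirichlet problem vanishes at the boundary is usually read from a homogeneous function. For the fractional $p$-Laplacian this function is $(x_N)_+^s$ at a smooth point \cite{IMS,DQ}. At a conical point it is one of the profiles of Biswas and Quaas \cite{BQ}, who deduce from them Hopf-type bounds and global H\"older regularity in Lipschitz domains. This approach needs a scale invariant operator, and outside the half-space it does not give the value of the exponent. We develop a different approach, which uses only convexity and rigid motions. It gives the boundary rate for a general class of isotropic operators, and it gives explicit information at corners.

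Let $N\ge2$ and $1<p\le q<\infty$. We consider
\begin{equation}\label{eq:L}
\LL u(x)=\mathrm{P.V.}\int_{\R^N}g\big(z,u(x)-u(x+z)\big)\,\nu(dz),\qquad g=\partial_tG .
\end{equation}
Here $\nu\ne0$ is a $\sigma$-finite Borel measure on $\R^N\setminus\{0\}$ and $G=G(z,t)$ is a Borel function, both invariant under $z\mapsto-z$. Each $G(z,\cdot)$ is even, strictly convex and $C^1$, with $G(z,0)=0$, and
\begin{equation}\label{eq:G}
p\,G(z,t)\le t\,g(z,t)\le q\,G(z,t),\qquad \int G\big(z,\min\{1,|z|\}\big)\,\nu(dz)<\infty .
\end{equation}
We call $\LL$ \emph{isotropic} if $\nu$ and $G(\cdot,t)$ are invariant under $O(N)$. The choice $G=|t|^p/p$, $\nu=|z|^{-N-sp}dz$ gives $\pl$. In general $\nu$ may be singular or finite, and $\LL$ need not have an order.

For a bounded open set $\Omega$, with $d(x):=\dist(x,\R^N\setminus\Omega)$, we study weak solutions of
\begin{equation}\label{mp}
\LL u=f\ \text{ in }\Omega,\qquad u=0\ \text{ in }\R^N\setminus\Omega .
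\end{equation}
The results are expressed through the function
\[
\Lambda(r,t):=\int G\Big(z,\,t\min\Big\{1,\frac{|z|}r\Big\}\Big)\,\nu(dz).
\]
For $r,R,\lambda>0$, define the positive numbers $V(r)$, $m=m(R,\lambda)$ and $F=F(R,\lambda)$ by
\begin{equation}\label{eq:VF}
\Lambda\big(r,V(r)\big)=1,\qquad \Lambda(R,m)=\lambda m=F .
\end{equation}
We say that $\Omega$ is \emph{$C^{1,1}$ at scale $\rho$} if each boundary point is touched by an interior and an exterior ball of radius $\rho$. Our first result concerns such sets.

\begin{theorem}\label{mt}
Let $\LL$ be isotropic, let $\Omega\subset B_R$ be $C^{1,1}$ at scale $\rho$, and let $\lambda>0$. There are $c,C>0$, depending only on $N,p,q$ and $R/\rho$, for which the following hold.
\begin{itemize}
\item[(a)] If $u$ solves \eqref{mp} and $|f|\le\lambda$, then $\Lambda(d(x),u(x))\le CF$ a.e.\ in $\Omega$.
\item[(b)] If $u\ge0$ in $\R^N$ and $\LL u\ge\lambda$ in $\Omega$, then $\Lambda(d(x),u(x))\ge cF$ a.e.\ in $\Omega$.
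\item[(c)] \textup{(Hopf-type lemma)} Assume that $\Omega$ is connected and $0\in\supp\nu$. Let $u\ge0$ in $\R^N$ satisfy $\LL u\ge0$ in $\Omega$, and let $u$ have a positive lower bound on some ball in $\Omega$. Then $u\ge c_uV(d)$ a.e.\ in $\Omega$ for some $c_u>0$.
\item[(d)] The solution $w$ of \eqref{mp} with $f\equiv\lambda$ satisfies $w\asymp V(d)$ in $\Omega$ and $\|w(\cdot+b)-w\|_\infty=O(V(|b|))$. It has a representative continuous in $\R^N$ if and only if $\int G(z,1)\,\nu(dz)=\infty$.
\end{itemize}
\end{theorem}

For example, let $G=|t|^p/p$ and $H(r):=\int\min\{1,|z|/r\}^p\,\nu(dz)$. For every rotation invariant $\nu$, the solution with $f\equiv1$ in $B_R$ satisfies
\begin{equation}\label{eq:levy}
w(x)\asymp H(R)^{-\frac1{p(p-1)}}\,H(R-|x|)^{-\frac1p},
\end{equation}
with constants depending only on $N$ and $p$. As $r\to0$, the profile is $V(r)\asymp|\log r|^{-1/p}$ for the kernel $|z|^{-N}\chi_{B_1}$ of order zero. It is $r^{\max s_i}$ for a finite sum $\sum(-\Delta_{p_i})^{s_i}$, whatever the $p_i$ are. It is $r^s$ for the fractional Orlicz operators, where $G=A(t/|z|^s)$ and $\nu=|z|^{-N}dz$.

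At corners the pointwise rate changes. Our second result shows that the mean rate does not. Put $\Omega_r:=\{x\in\Omega:d(x)<r\}$. A set is \emph{$r$-separated} if its points have mutual distances at least $r$. We say that $\Omega$ has \emph{exterior $(\kappa,\rho)$-cones}, where $0<\kappa\le\frac12$, if for each $\xi\in\partial\Omega$ there is $e\in\Sp$ with
\[
\overline B_{\kappa t}(\xi-te)\cap\Omega=\emptyset\qquad\text{for }0<t\le\rho .
\]
Every bounded Lipschitz domain has this property for some $\kappa,\rho$.

\begin{theorem}\label{thm:mean}
Let $\Omega\subset B_R$ be open, $0<\rho\le R$ and $\lambda>0$.
\begin{itemize}
\item[(a)] Let $\Omega$ contain a ball of radius $\rho$. If $u\ge0$ in $\R^N$ and $\LL u\ge\lambda$ in $\Omega$, then
\[
\int_{\Omega_r}\Lambda(r,u)\,dx\ge cFR^{N-1}r\qquad\text{for }0<r\le\rho,
\]
where $c=c(N,p,q,R/\rho)>0$. Isotropy is not needed here.
\item[(b)] Let $\LL$ be isotropic, $0\in\supp\nu$ and $\Omega$ connected. If $u$ is as in Theorem~\ref{mt}(c), then $\int_{\Omega_r}\Lambda(r,u)\,dx\ge c_ur$ for some $c_u>0$ and all small $r$.
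\item[(c)] Let $\LL$ be isotropic, let $\Omega$ have exterior $(\kappa,\rho)$-cones, and let $u$ solve \eqref{mp} with $|f|\le\lambda$. For $0<r\le R$ and every $r$-separated set $E\subset\partial\Omega$,
\begin{equation}\label{eq:pack}
\sum_{\xi\in E}\Lambda\big(r,\|u\|_{L^\infty(B_{2r}(\xi))}\big)\le CF\,(R/r)^{N-1},
\end{equation}
where $C=C(N,p,q,\kappa,R/\rho)$. In particular, $\int_{\Omega_r}\Lambda(r,u)\,dx\le CFR^{N-1}r$.
\end{itemize}
\end{theorem}

Parts (a) and (b) make no assumption on $\partial\Omega$. For the torsion function of $\pl$ in a Lipschitz domain, the theorem gives $\int_{\Omega_r}w^p\asymp r^{1+sp}$, exactly as in a ball.

We finally return to the cones $\mathcal C_\omega$ of \cite{BQ}, generated by $C^2$ domains $\omega\subset\Sp$ with $\overline\omega\ne\Sp$. The optimal Hopf exponent $\alpha^-(\omega)$ at the vertex is shown there to lie in $(0,\frac{sp}{p-1})$ and to equal $s$ for a half-space. Let $\omega_\theta^c$ be the complement in $\Sp$ of the closed cap of geodesic radius $\theta$ centred at $-e_N$.

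\begin{theorem}\label{thm:cone}
Let $\LL=\pl$ with $0<s<1<p$, and set $\alpha_*:=s-\frac{N-1}p$. Let $u$ solve \eqref{mp} in a bounded Lipschitz domain, with $f$ bounded.
\begin{itemize}
\item[(a)] If $sp>N-1$, then $\alpha^-(\omega)\ge\alpha_*$ for every $\omega$, and $\alpha^-(\omega^c_\theta)\le\alpha_*+C/|\log\theta|$ for small $\theta$, with $C=C(N,s,p)$. Hence $\inf_\omega\alpha^-(\omega)=\alpha_*$.
\item[(b)] If $sp>N-1$, then $|u|\le Cd^{\alpha_*}$. No larger exponent is valid in all Lipschitz domains.
\item[(c)] If $\max\{0,\alpha_*\}<\alpha\le s$, the set of $\xi\in\partial\Omega$ with $\limsup_{r\to0}r^{-\alpha}\|u\|_{L^\infty(B_r(\xi))}>0$ has Hausdorff dimension at most $N-1-p(s-\alpha)$.
\end{itemize}
\end{theorem}

\noindent\textbf{Novelty and related work.}
For $\pl$ in $C^{1,1}$ domains, the rate $d^s$ is due to \cite{IMS,DQ}, and a boundary Harnack inequality in Reifenberg flat domains is proved in \cite{Ny} for $2\le p<\frac2{1-s}$. Regularity up to the boundary and Hopf lemmas for fractional Orlicz operators are studied in \cite{FSV,OS}. All these operators have a fixed order.

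Much more general kernels have been treated in the linear case. For $p=2$, estimate \eqref{eq:levy} is the analytic form of a bound on mean exit times. Bogdan, Grzywny and Ryznar \cite{BGR} proved it under a condition on the renewal function, and conjectured it for all isotropic L\'evy processes with dimensional constants. See also \cite{Uni} for unimodal processes without scaling, \cite{HLS} for the logarithmic Laplacian, and \cite{GR} for general linear operators of order $2s$. The Fourier and probabilistic tools of the linear theory are not available for \eqref{eq:L}. As far as we know, Theorem~\ref{mt} is the first sharp boundary estimate for nonlinear operators with an arbitrary isotropic kernel.

For $\pl$ with $p\ge2$, the upper bounds in Theorems~\ref{thm:mean} and \ref{thm:cone} are close to what follows from the Besov estimate of Borthagaray, Li and Nochetto \cite{BLN}, which extends Savar\'e's translation method \cite{Sav}. In that case the new points are the lower bounds and the optimality. Theorem~\ref{thm:cone}(a) is the nonlocal counterpart of the exponent $1-\frac{N-1}p$ of the $p$-Laplacian outside a half-line; see \cite{KM,ALV}. For the fractional Laplacian in the slit plane, see \cite{BJ}. We do not study the continuity of $u/V(d)$, nor the existence and uniqueness questions left open in \cite{BQ}.

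\medskip
The method is as follows. Removing a layer of width $r$ from a domain changes the minimal energy by about the integral of $\Lambda(r,u)$ over the layer. If we remove about $R/r$ layers in succession, the total change is of order $FR^N$. Hence one step costs at most, and one step at least, a constant times $FR^{N-1}r$. We do not know which steps these are. However, the domains are chosen so that a translation and the comparison principle carry the estimate from any step back to $\Omega$. In a ball or an annulus, symmetry turns the mean estimate into a pointwise one.

The link between translations and boundary energy goes back to Rellich's identity and to the energy release rate of fracture mechanics. Our one-step estimates are in the spirit of Alt and Caffarelli \cite{AC}, with a tail bound modelled on \cite{DKP}. The choice of a good step resembles Struwe's monotonicity trick \cite{Str}.

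Section~\ref{sec:prel} contains preliminaries, and Section~\ref{sec:step} the one-step estimates. Theorems~\ref{thm:mean}, \ref{mt} and \ref{thm:cone} are proved in Sections~\ref{sec:mean}, \ref{sec:point} and \ref{sec:cone}, respectively.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation and notions of solution}
Inequalities between functions hold almost everywhere, and suprema and infima of functions are essential ones. Unless stated otherwise, $c,C>0$ depend only on $N,p,q$. We often omit the variable $z$ in $G$ and $g$. By \eqref{eq:G}, for $M\ge1$, $t\ge0$ and $a,b\in\R$,
\begin{gather}
M^pG(t)\le G(Mt)\le M^qG(t),\quad g(Mt)\le\tfrac qpM^{q-1}g(t),\quad |g(a)b|\le q\big(G(a)+G(b)\big),\label{eq:elem}\\
M^p\Lambda(r,t)\le\Lambda(r,Mt)\le M^q\Lambda(r,t),\qquad \Lambda(Mr,t)\le\Lambda(r,t)\le M^q\Lambda(Mr,t).\label{eq:Lam}
\end{gather}
Thus the numbers in \eqref{eq:VF} are well defined, $V$ is nondecreasing, and $m\to0$ as $\lambda\to0$. Also $m(R,\lambda)\le m(MR,\lambda)\le M^{q/(p-1)}m(R,\lambda)$. So $m$ and $F$ change by bounded factors when $R$ does.

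Write $\delta u(x,z):=u(x+z)-u(x)$ and $d\sigma:=\frac12\nu(dz)\,dx$, and set
\[
\EE(u):=\int G(\delta u)\,d\sigma,\qquad \langle\LL u,\varphi\rangle:=\int g(\delta u)\,\delta\varphi\,d\sigma .
\]
By Fubini's theorem these quantities do not see Lebesgue null sets. For a bounded open set $D$, let $X(D)$ be the vector lattice of measurable $v$ with $v=0$ outside $D$ and $\EE(v)<\infty$. We say that $u$ has \emph{finite energy at $D$} if $G(\delta u)$ is $\sigma$-integrable on $\{x\in D\text{ or }x+z\in D\}$.

\begin{definition}
A solution of \eqref{mp} is a function $u\in X(\Omega)$ with $\langle\LL u,\varphi\rangle=\int f\varphi$ for all $\varphi\in X(\Omega)$. We write $\LL u\ge f$ in $\Omega$ if, for every open $D\Subset\Omega$, $u$ has finite energy at $D$ and $\langle\LL u,\varphi\rangle\ge\int f\varphi$ for all $0\le\varphi\in X(D)$.
\end{definition}

If $0\le\eta\le1$ is $\frac1r$-Lipschitz and vanishes outside a ball of radius $2r$, then $|\delta\eta|\le\min\{1,|z|/r\}$, and so
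\begin{equation}\label{eq:cut}
\EE(t\eta)\le Cr^N\Lambda(r,t).
\end{equation}
By convexity, for every function $v$ and every integer $n\ge1$,
\begin{equation}\label{eq:chain}
G\Big(z,\frac{v(x+nz)-v(x)}n\Big)\le\frac1n\sum_{i=0}^{n-1}G\big(z,\delta v(x+iz,z)\big).
\end{equation}
Take $n=\lceil2R/|z|\rceil\le3\max\{1,R/|z|\}$ and integrate over $x\in B_R$ and over $z$. This gives the Poincar\'e inequality
\begin{equation}\label{eq:poin}
\int\Lambda(R,v)\,dx\le C\EE(v)\qquad\text{for }v\in X(B_R).
\end{equation}

\subsection{The toolbox: comparison and torsion functions}

\begin{lemma}[Comparison]\label{lem:comp}
Let $u,v$ have finite energy at a bounded open set $D$, and let $v\le u$ outside $D$. Then $\varphi:=(v-u)_+\in X(D)$. If $\langle\LL v,\varphi\rangle\le\langle\LL u,\varphi\rangle$, then $v\le u$.
\end{lemma}

\begin{proof}
The first claim follows from $|\delta\varphi|\le|\delta u|+|\delta v|$. Since $g$ is strictly increasing, $(g(\delta v)-g(\delta u))\delta\varphi$ is positive wherever $\delta\varphi\ne0$. Hence $\EE(\varphi)=0$, and $\varphi=0$ by \eqref{eq:poin}.
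\end{proof}

For $0\le f\in L^\infty(\R^N)$ and a bounded open set $D$, put
\[
I(v):=\EE(v)-\int fv,\qquad T_f(D):=-\min_{X(D)}I\ \ge0 .
\]
The functional $I$ is coercive in $L^p$ by \eqref{eq:poin} and \eqref{eq:Lam}. It is strictly convex, and it is lower semicontinuous by Fatou's lemma. So it has a unique minimizer $w_{D,f}$, which solves \eqref{mp} in $D$. Clearly $T_f$ is nondecreasing in $D$. By Lemma~\ref{lem:comp}, $w_{D,f}$ is nonnegative and nondecreasing in $D$ and $f$. If $\LL$ is isotropic and $D,f$ are radial, then $w_{D,f}$ is radial by uniqueness.

Convexity of $G$ gives $I(\max\{u,v\})+I(\min\{u,v\})\le I(u)+I(v)$. Therefore
\begin{equation}\label{eq:super}
T_f(D_1)+T_f(D_2)\le T_f(D_1\cup D_2)+T_f(D_1\cap D_2).
\end{equation}
For $w=w_{\Omega,\lambda}$ and $b\in\R^N$, compare $w(\cdot\pm b)$ with $w+\sup_{\{d\le|b|\}}w$ in $\Omega\cap(\Omega\mp b)$. This gives
\begin{equation}\label{eq:mod}
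\|w(\cdot+b)-w\|_\infty\le\sup_{\{d\le|b|\}}w .
\end{equation}

\subsection{Elementary lemmas}

\begin{lemma}[Sliding]\label{lem:slide}
If $u\ge w(\cdot-b)$ for every $b$ in an open set $O$, then $u(x)\ge\sup_{x-O}w$ for a.e.\ $x$. If $w$ is radial, this supremum depends only on the set of radii $\{|x-b|:b\in O\}$.
\end{lemma}

\begin{proof}
The first claim is Fubini's theorem. For the second, countably many rotations of $x-O$ cover the union of all its rotations.
\end{proof}

\begin{lemma}[Balls]\label{lem:ball}
We have $\|w_{B_R,\lambda}\|_\infty\le Cm$ and $cFR^N\le T_\lambda(B_R)\le CFR^N$.
\end{lemma}

\begin{proof}
Let $\bar w$ be the mean of $w=w_{B_R,\lambda}$ over $B_R$. Since $\EE(w)\le\lambda\int w$, \eqref{eq:poin} and Jensen's inequality give $\Lambda(R,\bar w)\le C\lambda\bar w$. Hence $\bar w\le Cm$ by \eqref{eq:Lam}, and $T_\lambda(B_R)\le\lambda\int w\le CFR^N$.

Testing with $\varepsilon m(1-|x|/R)_+$ and using \eqref{eq:cut} gives $T_\lambda(B_R)\ge(c\varepsilon-C\varepsilon^p)FR^N$ for $0<\varepsilon<1$. We fix $\varepsilon$ small.

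Finally, $w_{B_{3R},\lambda}\ge w(\cdot-b)$ for $|b|<2R$. So $w_{B_{3R},\lambda}\ge\|w\|_\infty$ on $B_R$ by Lemma~\ref{lem:slide}. The bound for the mean over $B_{3R}$ gives $\|w\|_\infty\le Cm$.
\end{proof}

\begin{lemma}[Strong minimum principle]\label{lem:smp}
Let $\LL$ be isotropic, $0\in\supp\nu$ and $D$ connected. If $w=w_{D,f}\not\equiv0$, then $w$ does not vanish identically on any nonempty open subset of $D$.
\end{lemma}

\begin{proof}
Let $Z$ be the largest open subset of $D$ on which $w=0$. For $0\le\varphi\in C_c^\infty(Z)$,
\[
0\le\langle\LL w,\varphi\rangle\le-\int g\big(w(x+z)\big)\varphi(x)\,d\sigma .
\]
So the continuous function $z\mapsto\int_Zw(x+z)\,dx$ vanishes $\nu$-a.e., hence on $\supp\nu$. Thus $(Z+z)\cap D\subset Z$ for $z\in\supp\nu$. The support contains spheres $\partial B_\varepsilon$ with $\varepsilon$ arbitrarily small, and $\partial B_\varepsilon+\partial B_\varepsilon=\overline B_{2\varepsilon}$. Therefore $Z$ is closed in $D$. Since $Z\ne D$, it is empty.
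\end{proof}

\begin{lemma}\label{lem:alg}
For $a_1,a_2\in[-4t,4t]$ and $\eta_1,\eta_2\in[0,1]$,
\[
g(a_1-a_2)\,(\eta_1^qa_1-\eta_2^qa_2)\ge-C\,G\big(t(\eta_1-\eta_2)\big).
\]
\end{lemma}

\begin{proof}
We may assume $\eta_1\ge\eta_2$ and $\eta_1>0$. Put $a:=|a_1-a_2|$ and $b:=4qt(\eta_1-\eta_2)$. Since $\eta_1^qa_1-\eta_2^qa_2=\eta_1^q(a_1-a_2)+a_2(\eta_1^q-\eta_2^q)$, the left-hand side is at least $\eta_1^{q-1}g(a)(\eta_1a-b)$. This is nonnegative unless $\eta_1a<b$. In that case \eqref{eq:elem} gives $\eta_1^{q-1}g(a)\,b\le\frac qp\,g(\eta_1a)\,b\le\frac qp\,g(b)\,b\le CG(b)$.
\end{proof}

\section{The energy released by a boundary layer}\label{sec:step}

In this section $D'\subset D$ are bounded open sets, $0\le f\in L^\infty(\R^N)$, $w:=w_{D,f}$ and $v:=w_{D',f}$. Thus $0\le v\le w$ and $T_f(D)-T_f(D')=I(v)-I(w)$.

\begin{proposition}\label{prop:low}
$\displaystyle T_f(D)-T_f(D')\ge(p-1)\int_{\{x\notin D',\ x+z\notin D'\}}G(\delta w)\,d\sigma$.
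\end{proposition}

\begin{proof}
Testing the equation for $w$ with $v-w$ gives
\[
I(v)-I(w)=\int\big[G(\delta v)-G(\delta w)-g(\delta w)(\delta v-\delta w)\big]\,d\sigma .
\]
The integrand is nonnegative. Where $\delta v=0$, it equals $g(\delta w)\delta w-G(\delta w)\ge(p-1)G(\delta w)$.
\end{proof}

\begin{proposition}\label{prop:up}
Let $r>0$, $W:=w_{D+B_{2r},f}$, and let $u\ge0$ in $\R^N$. Assume one of the following:
\begin{itemize}
\item[(i)] $f\equiv\lambda$, and $\LL u\ge\lambda$ in $D+B_{6r}$;
\item[(ii)] $\LL u\ge0$ in $D+B_{6r}$, and $u\ge\|W\|_\infty$ on $\supp f+B_{3r}$.
\end{itemize}
Then there is an $r$-separated set $E\subset D\setminus D'$ such that
\begin{equation}\label{eq:up}
T_f(D)-T_f(D')\le Cr^N\sum_{y\in E}\Lambda\Big(r,\inf_{B_r(y)}u\Big)\le C\int_{(D\setminus D')+B_r}\Lambda(r,u)\,dx .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: localization.} For $\varphi$ of finite energy and bounded support, set $\mu(\varphi):=\int f\varphi-\langle\LL v,\varphi\rangle$. This linear functional vanishes on $X(D')$. If $\varphi\ge0$ and $\varepsilon>0$, then $(v-\varepsilon\varphi)_+\in X(D')$. Since $f\ge0$,
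\[
I(v)\le I\big((v-\varepsilon\varphi)_+\big)\le I(v-\varepsilon\varphi).
\]
Letting $\varepsilon\to0$ gives $\mu(\varphi)\ge0$. Consequently $\mu(\varphi_1)\le\mu(\varphi_2)$ whenever $\varphi_1\le\varphi_2$ outside $D'$. By convexity, $I(v)-I(w)\le\mu(w-v)=\mu(w)$.

Let $E$ be a maximal $r$-separated subset of $D\setminus D'$. For $y\in E$ put
\[
\eta_y(x):=\min\{1,(2-|x-y|/r)_+\},\qquad t_y:=\sup_{B_{2r}(y)}W,\qquad \psi_y:=\eta_y^q\,(t_y+v).
\]
The functions $v\le w\le W$ are bounded by Lemma~\ref{lem:ball}, so $\psi_y$ has finite energy. The balls $B_r(y)$ cover $D\setminus D'$, so $w\le\sum\psi_y$ outside $D'$. Therefore
\begin{equation}\label{eq:loc}
T_f(D)-T_f(D')\le\sum_{y\in E}\mu(\psi_y).
\end{equation}

\emph{Step 2: the local bound.} We claim that $\mu(\psi_y)\le Cr^N\Lambda(r,t_y)$. Drop the index $y$. We may assume $t>0$, since otherwise $\psi=0$. Only pairs $\{x,x+z\}$ with a point in $\{\eta>0\}$ contribute to the integrals below. Call such a pair \emph{low} if $W\le3t$ at both points, and \emph{high} otherwise. In a high pair, one point $x_1$ has $\eta(x_1)>0$ and $W(x_1)\le t$. The other point $x_2$ has $W(x_2)>3t$ and $\eta(x_2)=0$. Set
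\[
J:=\int_{\rm high}\eta(x_1)^q\,g\big(W(x_2)-W(x_1)\big)\,d\sigma\ \ge0 .
\]
Test the equation for $W$ with $\eta^q(2t-W)$, which belongs to $X(D+B_{2r})$ and is at least $t\eta^q$. High pairs contribute at most $-tJ$. On low pairs, apply Lemma~\ref{lem:alg} to the values of $W-2t$. We obtain
\begin{equation}\label{eq:tail}
t\int f\eta^q+tJ\le C\EE(t\eta).
\end{equation}
Now consider $-\langle\LL v,\psi\rangle$. Low pairs contribute at most $C\EE(t\eta)$, by Lemma~\ref{lem:alg} applied to the values of $t+v$. On a high pair $W(x_2)\le\frac32(W(x_2)-W(x_1))$, so the integrand is
\[
g\big(v(x_2)-v(x_1)\big)\psi(x_1)\le2t\,\eta(x_1)^qg\big(W(x_2)\big)\le Ct\,\eta(x_1)^qg\big(W(x_2)-W(x_1)\big).
\]
Hence $\mu(\psi)\le2t\int f\eta^q+CtJ+C\EE(t\eta)$. The claim follows from \eqref{eq:tail} and \eqref{eq:cut}.

\emph{Step 3: passage to $u$.} For $|b|<3r$, the set $D+B_{2r}+b$ is compactly contained in $D+B_{6r}$. Lemma~\ref{lem:comp} gives $W(\cdot-b)\le u$. In case (ii) we use here that $(W(\cdot-b)-u)_+$ vanishes on the support of $f(\cdot-b)$. By Lemma~\ref{lem:slide}, $u\ge t_y$ on $B_r(y)$. Together with \eqref{eq:loc} and Step~2, this proves the first inequality in \eqref{eq:up}. The second holds because the balls $B_{r/2}(y)$ are disjoint.
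\end{proof}

\section{Hopf-type bounds and decay in the mean}\label{sec:mean}

\begin{proof}[Proof of Theorem~\ref{thm:mean}\textup{(a)} and \textup{(b)}]
Fix $e\in\Sp$, put $h:=r/12$, and let
\[
D_0:=\{d>6h\},\qquad D_k:=\bigcap_{i=0}^k(D_0+ihe).
\]
Then $D_k+B_{6h}\subset\Omega+khe$, and
\[
(D_k\setminus D_{k+1})-khe\subset D_0\setminus(D_0+he)\subset\{6h<d\le7h\}.
\]
We apply Proposition~\ref{prop:up} at scale $h$ to $D_{k+1}\subset D_k$ and to $u(\cdot-khe)$. Whenever (i) or (ii) holds, it gives
\begin{equation}\label{eq:onestep}
T_f(D_k)-T_f(D_{k+1})\le C\int_{\Omega_r}\Lambda(r,u)\,dx .
\end{equation}

(a) Take $f\equiv\lambda$, so that (i) holds for all $k$. The set $D_0$ contains a ball of radius $\rho/2$, and $D_n=\emptyset$ for $n=\lceil2R/h\rceil$. Summing \eqref{eq:onestep} over $0\le k<n$ gives
\[
T_\lambda(B_{\rho/2})\le C\,\frac Rr\int_{\Omega_r}\Lambda(r,u)\,dx .
\]
The conclusion follows from Lemma~\ref{lem:ball}.

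(b) Let $u\ge a>0$ on $B_{4\ell}(x_0)\subset\Omega$. By Lemma~\ref{lem:ball} we may choose $\lambda$ so small that $w_{\Omega,\lambda}\le a$. Put $f:=\lambda\chi_{B_\ell(x_0)}$ and $P:=\{x:x\cdot e>\ell+\inf_{y\in\Omega}y\cdot e\}$. Fix a connected open set $D_*\Subset\Omega$ that contains $B_\ell(x_0)$ and is not contained in $\overline P$. By Lemma~\ref{lem:smp}, $w_{D_*,f}\notin X(D_*\cap P)$. By uniqueness of the minimizer,
\[
\gamma:=T_f(D_*)-T_f(D_*\cap P)>0 .
\]
Let $r$ be so small that $D_*\subset D_0$ and $3h\le\ell$, and let $n:=\lceil\ell/h\rceil$. Then (ii) holds for $k<n$, and $D_n\subset D_0\cap P$. Applying \eqref{eq:super} to $D_*$ and $D_0\cap P$ gives $T_f(D_0)-T_f(D_n)\ge\gamma$. It remains to sum \eqref{eq:onestep} over $k<n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mean}\textup{(c)}]
Constants may now depend also on $\kappa$ and $R/\rho$. Since $|u|\le w_{\Omega,\lambda}$, we may assume $u=w_{\Omega,\lambda}$. Put $t_\xi:=\sup_{B_{2r}(\xi)}u$; by Lemma~\ref{lem:ball}, $t_\xi\le Cm$. Using a finite $\frac\kappa2$-net of $\Sp$, we split $E$ into boundedly many parts and replace $\kappa$ by $\kappa/2$. Thus we may assume that one direction $e$ serves for all $\xi\in E$. Put $h:=3r/\kappa$. If $h>\rho/8$, then $\#E\le C$ and $\Lambda(r,t_\xi)\le CF$, which gives \eqref{eq:pack}. So let $h\le\rho/8$.

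\emph{Step 1: a family of growing cones.} For $0<\tau\le\rho$ set
\[
K_\tau:=\bigcup_{\xi\in E}\ \bigcup_{0\le t\le\tau}\overline B_{\kappa t}\big(\xi+(\tau-t)e\big),\qquad D_\tau:=B_{3R}\setminus K_\tau,\qquad w_\tau:=w_{D_\tau,\lambda}.
\]
The compact sets $K_\tau$ increase with $\tau$. Moreover $K_\tau-\tau e$ is disjoint from $\Omega$, and $K_\tau+\overline B_{3r}\subset K_{\tau+h}$.

Fix $\tau\in[\rho/2,\rho-2h]$. Then $\Omega+b\subset D_\tau$ for all $b\in B_{3r}((\tau+h)e)$. By Lemma~\ref{lem:slide},
\begin{equation}\label{eq:Axi}
w_\tau\ge t_\xi\quad\text{on }A_\xi:=B_{r/2}\big(\xi+(\tau+h)e\big).
\end{equation}
The balls $A_\xi$ are disjoint, and they lie in $D_\tau$ because $\xi\in\overline\Omega$.

Let $x\in A_\xi$, let $\zeta\in\Sp$ satisfy $|\zeta+e|\le\kappa/4$, and let $0\le t\le\tau$. The point $x+t\zeta$ is within distance $\kappa(t+h)/4$ of $\xi+(\tau+h-t)e$. The latter is the centre of a ball of radius $\kappa(t+h)$ in $K_{\tau+2h}$. If $t\ge h$, it is also the centre of a ball of radius $\kappa(t-h)$ in $K_\tau$. Hence
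\begin{equation}\label{eq:ray}
x+t\zeta\in K_{\tau+2h}\ \text{ for }0\le t\le\tau,\qquad x+t\zeta\in K_\tau\ \text{ for }2h\le t\le\tau .
\end{equation}

\emph{Step 2: the energy released in one step.} Let $Z$ be the set of $z\ne0$ with $|z|\le\rho/4$ and $|z/|z|+e|\le\kappa/4$. For $z\in Z$ take $n:=\lceil2h/|z|\rceil$. Then $2h\le n|z|\le\rho/2\le\tau$ and $1/n\ge c\min\{1,|z|/r\}$. By \eqref{eq:ray}, for $x\in\bigcup A_\xi$ the points $x,x+z,\dots,x+nz$ lie outside $D_{\tau+2h}$, and the last one lies outside $D_\tau$. Integrate \eqref{eq:chain} over $\bigcup A_\xi$ and use \eqref{eq:Axi}:
\[
cr^N\sum_{\xi\in E}G\big(z,t_\xi\min\{1,|z|/r\}\big)\le\int_{\{x\notin D_{\tau+2h},\ x+z\notin D_{\tau+2h}\}}G(z,\delta w_\tau)\,dx .
\]
We integrate over $Z$ with respect to $\nu$. By isotropy, the integral of the left-hand side over $Z$ is a fixed fraction of its integral over $\overline B_{\rho/4}$. Proposition~\ref{prop:low} then gives
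\begin{equation}\label{eq:Sigma}
r^N\Sigma\le C\big(T_\lambda(D_\tau)-T_\lambda(D_{\tau+2h})\big),\qquad \Sigma:=\sum_{\xi\in E}\int_{|z|\le\rho/4}G\big(z,t_\xi\min\{1,|z|/r\}\big)\,\nu(dz).
\end{equation}
Since $A_\xi\subset D_\tau\setminus D_{\tau+2h}$, we also have $r^N\#E\le C(|D_\tau|-|D_{\tau+2h}|)$.

\emph{Step 3: summation.} Sum these two inequalities over $\tau=\rho/2+2kh$, where $0\le k<\lfloor\rho/(4h)\rfloor$. There are at least $cR/r$ terms. The right-hand sides telescope, and $T_\lambda(B_{3R})\le CFR^N$. Hence
\[
\Sigma\le CF(R/r)^{N-1},\qquad \#E\le C(R/r)^{N-1}.
\]
The region $|z|>\rho/4$ contributes at most $\Lambda(\rho/4,Cm)\le CF$ to each $\Lambda(r,t_\xi)$. This proves \eqref{eq:pack}.

If $E$ is a maximal $r$-separated subset of $\partial\Omega$, the balls $B_{2r}(\xi)$ cover $\{x\in\Omega:d(x)\le r\}$. The integral bound follows.
\end{proof}

\section{Pointwise estimates and global regularity}\label{sec:point}

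In this section $\LL$ is isotropic, and constants may depend on $R/\rho$.

\begin{proof}[Proof of Theorem~\ref{mt}\textup{(a)}, \textup{(b)} and \textup{(d)}]
(a) Let $\xi\in\partial\Omega$ have the exterior ball $B_\rho(y)$. Then $\Omega\subset A:=B_{3R}(y)\setminus\overline B_\rho(y)$, so $|u|\le w_{A,\lambda}$. The annulus $A$ has exterior $(\frac12,\rho)$-cones. Apply \eqref{eq:pack} to $w_{A,\lambda}$ and a maximal $r$-separated set $E\subset\partial B_\rho(y)$ containing $\xi$. All terms of the sum are equal by symmetry, and $\#E\ge c(\rho/r)^{N-1}$. Hence $\Lambda(r,\|u\|_{L^\infty(B_{2r}(\xi))})\le CF$ for $r\le R$. Finitely many such balls cover $\{x\in\Omega:d\le r\}$. Taking $r=2^{-j}R$ and using \eqref{eq:Lam} proves (a).

(b) Let $w:=w_{B_{\rho/2},\lambda}$, and let $S(r)$ be the supremum of $w$ on $\{\rho/2-r<|x|<\rho/2\}$. This shell has measure at most $C\rho^{N-1}r$. So Theorem~\ref{thm:mean}(a) gives
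\[
\Lambda(r,S(r))\ge cF\qquad\text{for }0<r\le\rho/2 .
\]
By comparison, $u\ge w(\cdot-b)$ for all $b$ in the open set $O:=\{d>\rho/2\}$. Each $x\in\Omega$ lies in a ball $B_\rho(x_0)\subset\Omega$ with $|x-x_0|=(\rho-d(x))_+$. Indeed, if $d(x)<\rho$, take the interior ball at a nearest boundary point. As $b$ ranges over $B_{\rho/2}(x_0)\subset O$, the radii $|x-b|$ cover the interval $((\rho/2-d(x))_+,\rho/2)$. By Lemma~\ref{lem:slide},
\begin{equation}\label{eq:slide}
u(x)\ge S\big(\min\{d(x),\rho/2\}\big)\qquad\text{for a.e. }x\in\Omega .
\end{equation}
Since $d\le R$, part (b) follows from \eqref{eq:Lam}.

(d) Parts (a), (b) and \eqref{eq:Lam} give $w\asymp V(d)$, and \eqref{eq:mod} gives the modulus of continuity. Thus $w$ has a continuous representative exactly when $V(0+)=0$. By monotone convergence, $\Lambda(r,t)\to\int G(z,t)\,\nu(dz)$ as $r\to0$. So $V(0+)=0$ exactly when $\int G(z,1)\,\nu(dz)=\infty$.
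\end{proof}

For part (c) we assume $0\in\supp\nu$ and use a barrier whose source lies away from the boundary. Given $0<\varepsilon<R_0$ and $a>0$, let
\begin{equation}\label{eq:bar}
w:=w_{B_{R_0},\,\lambda\chi_{B_\varepsilon}},\qquad\text{with $\lambda>0$ so small that }w\le a .
\end{equation}
This function is radial. It dominates $w_{B_\varepsilon,\lambda}$, so by Theorem~\ref{mt}(b) it has a positive lower bound on $B_{\varepsilon/2}$. Theorem~\ref{thm:mean}(b) therefore gives $c_w>0$ with
\begin{equation}\label{eq:barlow}
\sup_{\{R_0-r<|x|<R_0\}}w\ge c_wV(r)
\end{equation}
for small $r$. After decreasing $c_w$, this holds for all $r\le R_0$. Suppose that $u\ge0$ in $\R^N$ and $\LL u\ge0$ in $\Omega$. By Lemma~\ref{lem:comp},
\begin{equation}\label{eq:barcomp}
u\ge w(\cdot-b)\qquad\text{whenever }B_{R_0}(b)\Subset\Omega\text{ and }u\ge a\text{ on }B_\varepsilon(b).
\end{equation}

\begin{lemma}\label{lem:pos}
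Let $0\in\supp\nu$, let $\Omega$ be a bounded connected open set, and let $u$ be as in Theorem~\ref{mt}(c). Then $u$ has a positive lower bound on each compact subset of $\Omega$.
\end{lemma}

\begin{proof}
Let $P\ne\emptyset$ be the open set of points of $\Omega$ near which $u$ has a positive lower bound. Let $x_0\in P$ and $0<R_0<d(x_0)$. Choose $0<\varepsilon<\min\{R_0,d(x_0)-R_0\}$ and $a>0$ with $u\ge a$ on $B_{2\varepsilon}(x_0)$. Then \eqref{eq:barcomp} holds for $b\in B_\varepsilon(x_0)$. By Lemma~\ref{lem:slide} and \eqref{eq:barlow}, $u\ge c_wV(\varepsilon/2)$ on the set where $\big||x-x_0|-R_0\big|<\varepsilon/2$. Hence $B_{d(x_0)}(x_0)\subset P$. So $P$ is closed in $\Omega$, and $P=\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt}\textup{(c)}]
By Lemma~\ref{lem:pos}, $u\ge a>0$ on $\{d\ge\rho/4\}$. Take $w$ from \eqref{eq:bar} with $R_0=\rho/2$ and $\varepsilon=\rho/4$. Then \eqref{eq:barcomp} holds whenever $d(b)>\rho/2$. Hence \eqref{eq:slide} holds with this $w$, and \eqref{eq:barlow} completes the proof.
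\end{proof}

\section{The range of the exponent $\alpha^-$}\label{sec:cone}

Now $\LL=\pl$, so that $\Lambda(r,t)=c(N,s,p)\,|t|^pr^{-sp}$. Constants may depend on $N,s,p$. We use three known facts.

\begin{itemize}
\item[\textbf{(K1)}] \textbf{The exponent $\alpha^-$} (\cite[Theorem~1.3(a),(e) and Section~7]{BQ}). The number $\alpha^-(\omega)\in(0,\frac{sp}{p-1})$ is invariant under rotations and nonincreasing in $\omega$. There is a continuous $U\ge0$, homogeneous of degree $\alpha^-(\omega)$, which is a positive viscosity supersolution of $\pl U\ge0$ in $\mathcal C_\omega$. Let $v\ge0$ be bounded and continuous in $\R^N$, and a positive viscosity supersolution in $\mathcal C_\omega\cap B_1$. Then for each $e\in\omega$ there is $c>0$ with $v(te)\ge ct^{\alpha^-(\omega)}$ for small $t>0$.
\item[\textbf{(K2)}] \textbf{Weak and viscosity supersolutions} (\cite{KKL}). For bounded continuous functions the two notions of $\pl u\ge0$ coincide. By mollification, smooth test functions may be replaced by those of Section~\ref{sec:prel}.
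\item[\textbf{(K3)}] \textbf{Weak Harnack inequality} (\cite{DKP}; see \cite[(K4)]{BQ} for $sp\ge N$). There are $c,\gamma>0$ with the following property. If $u\ge0$ in $\R^N$ and $\pl u\ge0$ in $B_{2r}(x)$, then $\inf_{B_r(x)}u\ge c\big(r^{-N}\int_{B_r(x)}u^\gamma\big)^{1/\gamma}$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:cone}\textup{(c)}]
Put $r_j:=2^{-j}$ and $\beta:=N-1-p(s-\alpha)>0$. For $\varepsilon>0$, let $Z_j^\varepsilon$ be the set of $\xi\in\partial\Omega$ with $\|u\|_{L^\infty(B_{2r_j}(\xi))}\ge\varepsilon r_j^\alpha$. By \eqref{eq:pack}, $Z_j^\varepsilon$ is covered by $O(r_j^{-\beta})$ balls of radius $r_j$. Hence $\limsup_jZ_j^\varepsilon$ has dimension at most $\beta$. The set in the statement lies in the union of these sets over rational $\varepsilon>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}\textup{(a)} and \textup{(b)}]
Write $e:=e_N$, $\mathcal C:=\mathcal C_{\omega_\theta^c}$ and $\alpha:=\alpha^-(\omega^c_\theta)$, where $0<\theta<\pi/2$.

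\emph{Step 1: the lower bound.} Taking a single point in \eqref{eq:pack} gives $\|u\|^p_{L^\infty(B_{2r}(\xi))}=O(r^{sp-N+1})$, uniformly in $\xi\in\partial\Omega$. This is the estimate in (b).

Apply it to $w=w_{\Omega,1}$ in the Lipschitz domain $\Omega=\mathcal C\cap B_1$. By \eqref{eq:mod}, $w$ is continuous in $\R^N$. It is positive in $\Omega$, by Theorem~\ref{mt}(b) applied in balls. So (K1) and (K2) give
\begin{equation}\label{eq:axis}
c_\theta\,t^{\alpha}\le w(te)\le C_\theta\,t^{\alpha_*}\qquad\text{for small }t>0 .
\end{equation}
Thus $\alpha\ge\alpha_*$. After a rotation, every $\omega$ is contained in some $\omega_\theta^c$. Hence $\alpha^-(\omega)\ge\alpha_*$.

\emph{Step 2: pushing a needle.} Let $h:=\theta\le10^{-5}$ and $n:=\lfloor1/(16h)\rfloor$. For $0\le k\le n$ put
\[
D_k:=B_3\setminus\big\{(x',x_N):|x'|\le10h,\ x_N\le(100+k)h\big\}.
\]
Points of $B_4\setminus\mathcal C$ satisfy $|x'|\le4h$ and $x_N\le0$. Therefore $D_k+B_{6h}\subset(\mathcal C\cap B_4)+khe$. Fix $\lambda>0$ with $w_{B_4,\lambda}\le1$, and let $f:=\lambda\chi_{B_{1/16}(e)}$.

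Take $U$ from (K1), normalized by $\inf_{B_{1/4}(e)}U=1$. We truncate $U$ from above at a level larger than $\sup_{B_5}U$. This leaves it unchanged in $B_5$, and by (K2) we then have $\LL U\ge0$ in $\mathcal C\cap B_4$. For $k<n$, the function $U(\cdot-khe)$ satisfies condition (ii) of Proposition~\ref{prop:up} at scale $h$, for $D_{k+1}\subset D_k$.

The corresponding set $E$ has at most $C$ points, and $B_h(y-khe)\subset B_{25h}(100he)$ for $y\in E$. By (K3) and homogeneity,
\[
\inf_{B_h(y-khe)}U\le C\inf_{B_{25h}(100he)}U=C(100h)^\alpha .
\]
So \eqref{eq:up} gives $T_f(D_k)-T_f(D_{k+1})\le Ch^{N-sp+\alpha p}$. Summing over $k<n$,
\begin{equation}\label{eq:needle}
T_f(D_0)-T_f(D_n)\le Ch^{p(\alpha-\alpha_*)} .
\end{equation}

\emph{Step 3: the total energy released is bounded below.} Let $w:=w_{D_0,f}$, $v:=w_{D_n,f}$ and $\phi:=w-v$. The set $D_0$ contains $D_*:=B_3\cap\{x_N>\frac1{128}\}$, so $w\ge w_{D_*,f}$. The latter function does not depend on $h$, and Lemma~\ref{lem:pos} applies to it. Hence $w\ge c$ on the cylinder $\{|x'|\le10h,\ \frac1{32}\le x_N\le\frac1{16}\}$, with $c$ independent of $h$. On this cylinder $v=0$, so $\phi\ge c$ there.

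Since $sp>N-1$, we have the standard embeddings
\[
W^{s,p}(\R^N)\subset L^p\big(\R;W^{s,p}(\R^{N-1})\big)\subset L^p\big(\R;L^\infty(\R^{N-1})\big).
\]
Together with \eqref{eq:poin}, they give $\EE(\phi)\ge c$. Also $\EE(v),\EE(w)\le\lambda|B_3|$, because $v\le w\le1$. Since $I(\frac{v+w}2)\ge I(w)$, the uniform convexity of $L^p(d\sigma)$ yields
\[
T_f(D_0)-T_f(D_n)=I(v)-I(w)\ge\EE(v)+\EE(w)-2\,\EE\Big(\frac{v+w}2\Big)\ge c ,
\]
with $c>0$ independent of $\theta$.

By \eqref{eq:needle}, $c\le C\theta^{p(\alpha-\alpha_*)}$. Thus $\alpha\le\alpha_*+C/|\log\theta|$, which completes (a). Finally, $d(te)=t$ for small $t$ in the domain $\mathcal C\cap B_1$. So the lower bound in \eqref{eq:axis}, with $\theta$ small, excludes every exponent larger than $\alpha_*$ in (b).
\end{proof}

\end{document}
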